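\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\Upsilon}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\BG}{\mathbf G}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
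\numberwithin{equation}{section}

\begin{document}

\title[Thin wires and periodic spectral problems]
{Thin wires and periodic spectral problems in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider scalar second order periodic elliptic operators in dimension
$d\ge3$, with arbitrary bounded measurable coefficients, in the whole space or
in a periodic domain. We prove that their spectra are absolutely continuous
outside a set of infinite codimension, whether one varies the electric
potential or the conformal factor of the metric. In particular, one generic
perturbation makes all members of an analytic family absolutely continuous,
for any finite number of parameters. Neither symmetry nor unique continuation
is assumed. The proof continues the equations for a degenerate band
analytically to a medium threaded by thin conducting loops.
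\end{abstract}

\maketitle

\section{Introduction}

The spectrum of a periodic elliptic operator
\begin{equation}\label{ham:eq}
H=\sum_{j,l=1}^d (D_j-a_j)g_{jl}(D_l-a_l)+V,\qquad D_j=-i\p_j,
\end{equation}
is purely absolutely continuous unless it has a degenerate (flat) band, that
is, a Floquet eigenvalue independent of the quasi-momentum. L.~Thomas
\cite{Th} excluded such bands when the metric $\BG=\{g_{jl}\}$ is constant and
the magnetic potential $\ba=\{a_l\}$ vanishes. Variable $\ba$ was treated by
M.~Birman and T.~Suslina \cite{BS} for $d=2$, and by A.~Sobolev \cite{Sob} for
all $d$. In the plane a variable metric is also allowed. This was shown by
A.~Morame \cite{M}, and then by P.~Kuchment and S.~Levendorski\u{\i}
\cite{KL} using isothermal coordinates. E.~Shargorodsky and A.~Sobolev
\cite{SS} built these coordinates from quasi-conformal mappings. They covered
bounded measurable metrics of constant determinant in the plane, and H\"older
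metrics in simply connected planar waveguides.

For $d\ge 3$ isothermal coordinates do not exist in general.
L.~Friedlander \cite{F} proved absolute continuity for smooth operators with a
mirror symmetry. N.~Filonov \cite{Fil} found a metric, H\"older continuous of
every order less than one, for which $H$ has a compactly supported
eigenfunction. The statement for all smooth coefficients is Conjecture 6.13 of
the survey \cite{K2}. The closest result to ours is the recent paper
\cite{Gen}, which records this conjecture as open and proves the absence of
flat bands for generic leading coefficients. Generic absence of flat bands is
also known for the periodically perturbed Landau Hamiltonian \cite{Kl} and for
periodic graphs \cite{FK}.

A genericity theorem still allows a flat band to be the result of a single
coincidence. On graphs this happens. Attach two pendant vertices to each site
of the chain $\Z$. Then a flat band appears whenever the potential takes the
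same value at both of them, which is a condition of codimension one. In the
chiral model of twisted bilayer graphene, a two-dimensional elliptic system,
flat bands are likewise reached by tuning one parameter \cite{BEWZ}. It is
therefore natural to ask how many parameters must be tuned to produce a flat
band of \eqref{ham:eq}.

We show that for $d\ge3$ \textsl{no finite number suffices}: the operators
\eqref{ham:eq} that are not absolutely continuous form a set of infinite
codimension. The coefficients need only be bounded and measurable, and the
operator may act in the whole space, a waveguide, a layer or a perforated
domain. One consequence is that there is a single, arbitrarily small,
real-analytic potential $W$ such that $H+W$ is absolutely continuous for
\textsl{every} operator \eqref{ham:eq} whose coefficients are trigonometric
polynomials with a given period lattice. By \cite{Fil}, in our generality the
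exceptional set can be non-empty. We do not decide whether it is empty for
smooth coefficients, so the conjecture itself is not settled here.

Codimension is usually computed by linearisation, which is not enough in this
problem. If an eigenfunction is supported inside one cell, as in \cite{Fil},
then the first order shift of the corresponding band does not depend on the
quasi-momentum. Our argument is global instead. We multiply the metric by
$1+t\chi$, where $\chi\ge0$ describes many thin conducting loops, each winding
many times around the period cell. Curves have zero capacity for $d\ge3$. For
this reason the loops are almost invisible at quasi-momenta for which the
phase around them is trivial, and such quasi-momenta are almost dense. When
the phase equals $\pi$ and $t=1$, the loops force a function of bounded energy
to be small on a fine net of points, and this removes all the low spectrum.
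The first property makes a certain projection of analytic sets proper, and the
second shows that it is not surjective. Each such family of loops thus raises
the codimension by one.

It is well known in homogenisation theory that thin highly conducting fibres
create non-local interactions, see \cite{CS} and the references there. The
effect of a fine net of small grounded conductors is the ``crushed ice''
phenomenon of \cite{RT}. The use of thin channels to gain spectral flexibility
for $d\ge3$ goes back to Y.~Colin de Verdi\`ere \cite{CdV}. We borrow these
ideas, but prove all the estimates we need.

The results are stated in Sect.~\ref{main:sect}, and Sect.~\ref{prel:sect}
recalls the Floquet decomposition. In Sect.~\ref{wire:sect} we formulate the
properties of the wires and deduce that every degenerate band is isolated in
families of arbitrarily large dimension. The main theorems follow in
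Sect.~\ref{proof:sect}. The wires are constructed in Sect.~\ref{constr:sect},
and the auxiliary facts on analytic sets are proved in Sect.~\ref{an:sect}.

\section{Main results}\label{main:sect}

\subsection{Notation}
\textsl{Lattices and domains.}
Throughout, $d\ge3$ and $\Gamma\neq\{0\}$ is a discrete subgroup of $\R^d$.
We fix a connected open $\Gamma$-invariant set $\Om\subset\R^d$ such that
$\U=\Om/\Gamma$ is relatively compact in $\R^d/\Gamma$. Periodic functions on
$\Om$ are identified with functions on $\U$. The norm of $L^2(\U)$ is denoted
by $\|\cdot\|$, and $\xi\cdot\xi'$ is the bilinear product in $\C^d$.

\textsl{Coefficients.}
The coefficients are real and periodic, $\BG$ is symmetric, and
\begin{equation}\label{coef:eq}
c\,\mathbf I\le\BG\le C\,\mathbf I,\qquad \ba,\,V\in L^\infty(\U),\qquad
\sigma\in L^\infty(\p\U),
\end{equation}
with some $c,C>0$. We denote by $H=H(\BG,\ba,V,\sigma)$ the self-adjoint
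operator in $L^2(\Om)$ with the quadratic form
\begin{equation*}
\int_\Om\Bigl[\BG(\nabla-i\ba)u\cdot\overline{(\nabla-i\ba)u}+V|u|^2\Bigr]dx
+\int_{\p\Om}\sigma|u|^2dS .
\end{equation*}
For the Dirichlet problem the form is defined on $H^1_0(\Om)$, the last term
is omitted, and nothing is assumed about $\p\Om$. For the Neumann and third
boundary problems it is defined on $H^1(\Om)$, and $\p\Om$ is assumed to be
Lipschitz. Accordingly we write $\CD=H^1_0(\U)$ or $\CD=H^1(\U)$. In both cases
$\CD$ is embedded compactly in $L^2(\U)$ and continuously in
$L^{2d/(d-2)}(\U)$, and bounded functions with bounded gradient are dense in
$\CD$.

By an \textsl{analytic family} we mean a map
$\theta\mapsto(\BG_\theta,\ba_\theta,V_\theta,\sigma_\theta)$ on an open set
$\Theta\subset\R^m$, $m\ge0$, which is real-analytic with values in $L^\infty$
and satisfies \eqref{coef:eq} for each $\theta$. The case $m=0$ is that of a
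single operator.

\textsl{Spaces of perturbations.}

\begin{defn}\label{adm:defn}
A separable real Banach space $\CX$, continuously embedded in
$L^\infty(\U;\R)$, is called admissible if every real function of class
$C_0^\infty(\U)$ is a uniform limit of elements of $\CX$.
\end{defn}

For $\Om=\R^d$ examples are $C^l(\U)$, the spaces $H^l(\U)$ with $l>d/2$, and
the space of real-analytic functions with the norm
$\sum_\xi e^{|\xi|}|\hat w(\xi)|$.

\begin{defn}\label{codim:defn}
A subset of a separable real Banach space has codimension at least $n$ if it
is covered by countably many sets of the form $\{p\in U: f(p)=0\}$, where $U$
is open and $f:U\to\R^n$ is a real-analytic submersion. It has infinite
codimension if this is true for every $n$.
\end{defn}

These properties are preserved by countable unions. Codimension at least one
already implies that the set is meagre.

\subsection{Results}

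\begin{thm}\label{main:thm}
Let $(\BG_\theta,\ba_\theta,V_\theta,\sigma_\theta)$, $\theta\in\Theta$, be an
analytic family, and let $\CX$ be admissible. Then there is a set
$\CN\subset\CX$ of infinite codimension such that for every
$w\in\CX\setminus\CN$ and \textbf{every} $\theta\in\Theta$ the spectra of
\begin{equation}\label{two:eq}
H(\BG_\theta,\ba_\theta,V_\theta+w,\sigma_\theta)\qquad\text{and}\qquad
H(e^{w}\BG_\theta,\ba_\theta,V_\theta,\sigma_\theta)
\end{equation}
are purely absolutely continuous.
\end{thm}

The parameter $\theta$ may describe, for instance, coupling constants or the
material constants of a composite. After a change of variables it may also
describe all linear deformations of $\Om$ and $\Gamma$.

\begin{cor}\label{trig:cor}
Let $\Om=\R^d$ and let $\CX$ be admissible. For all $W\in\CX$ outside a set of
infinite codimension the following holds: $H+W$ is absolutely continuous for
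every elliptic operator \eqref{ham:eq} whose coefficients are real
$\Gamma$-periodic trigonometric polynomials.
\end{cor}

Indeed, the coefficients of degree not exceeding a given number form an
analytic family, and one takes the union of countably many exceptional sets.

There is also a Riemannian version.

\begin{thm}\label{lb:thm}
Let $\Om=\R^d$, let $g$ be a smooth periodic Riemannian metric, and let
$l>d/2$. Then the Laplace--Beltrami operator of $e^wg$ is absolutely
continuous for all real $w\in H^{l+2}(\U)$ outside a set of infinite
codimension.
\end{thm}

\section{Preliminary conclusions}\label{prel:sect}

\subsection{Floquet decomposition}
For $k\in\R^d$ put $\nabla_k=\nabla+i(k-\ba)$. We often use the diamagnetic
inequality $|\nabla|u||\le|\nabla_ku|$. Fix $\lambda\in\R$. For a
complex-valued $\om\in L^\infty(\U)$ define on $\CD$ the form
\begin{equation}\label{form:eq}
h_k(\om)[u,v]=\int_\U\Bigl[\om\,\BG\nabla_ku\cdot\overline{\nabla_kv}
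+(V-\lambda)u\bar v\Bigr]dx+\int_{\p\U}\sigma u\bar v\,dS .
\end{equation}
Let $\CB$ be the Banach space of bounded sesquilinear forms on $\CD$. We
regard its elements as operators from $\CD$ to its anti-dual.

The operator $H-\lambda$ is a direct integral of the operators associated with
the forms $h_k(1)$. The component of $k$ orthogonal to $\Gamma$ is immaterial,
since it is removed by a gauge transformation. The fibres are analytic in $k$
and have compact resolvents. This has the following standard consequence, see
\cite{K1}, \cite{FS} and \cite[Sect.~2]{SS}.

\begin{prop}\label{fl:prop}
The singular continuous spectrum of $H$ is empty. A number $\lambda$ is an
eigenvalue of $H$ if and only if $h_k(1)$ has a non-trivial kernel for every
$k\in\R^d$.
\end{prop}

The first statement also holds for periodic Laplace--Beltrami operators.

\subsection{Complex factors}
The boundary term in \eqref{form:eq} is bounded by
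$\e\|\nabla|u|\|^2+C_\e\|u\|^2$ for every $\e>0$ when $v=u$. Hence for
$\re\om\ge1/2$ we have
\[
\re h_k(\om)[u,u]\ge c\int_\U\re\om\,|\nabla_ku|^2dx-C\|u\|^2,
\]
with constants independent of $k$ and $\om$. It follows that $h_k(\om)$ is
Fredholm of index zero, and that every $u$ in its kernel satisfies
\begin{equation}\label{energy:eq}
\int_\U\re\om\,|\nabla_ku|^2dx\le C_0\|u\|^2,
\end{equation}
where $C_0$ is independent of $k$ and $\om$. We call $\om$ \textsl{degenerate}
if $h_k(\om)$ has a non-trivial kernel for all $k\in\R^d$.

If $A_0\in\CB$ is Fredholm of index zero, choose a finite rank operator $R$
such that $A_0+R$ is invertible. Then
\begin{equation}\label{det:eq}
\Delta(A)=\det\bigl(I-(A+R)^{-1}R\bigr)
\end{equation}
is holomorphic in a neighbourhood of $A_0$ in $\CB$, and it vanishes there
exactly at the non-invertible $A$. Suppose that $\om$ depends holomorphically
on a point of a domain in $\C^n$. Then for each $k$ the points at which
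$h_k(\om)$ is not invertible form a closed analytic set. An arbitrary
intersection of closed analytic sets is analytic \cite{Ch}. Therefore
\textsl{the points at which $\om$ is degenerate form a closed analytic set}.

\section{Wires. Isolation of degenerate bands}\label{wire:sect}

\subsection{Wires}
The next theorem lists the two properties of the conducting loops that we use.
It is proved in Sect.~\ref{constr:sect}.

\begin{thm}\label{wire:thm}
For every $\eta\in(0,1)$ there is a non-negative function
$\chi\in C_0^\infty(\U)$ with the following properties.
\begin{itemize}
\item[(i)] For each $k\in\R^d$ with $|k|\le\eta^{-1}$ there is a $k'\in\R^d$
with $|k'-k|\le\eta$ such that, for each $f\in\CD$ with $|f|+|\nabla f|\le1$,
one can find $f'\in\CD$ satisfying
\begin{equation}\label{invis:eq}
\|f'-f\|_{H^1}^2+\int_\U\chi|\nabla_{k'}f'|^2dx\le\eta .
\end{equation}
\item[(ii)] There is a $q\in\R^d$ such that
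\begin{equation}\label{opaque:eq}
\|u\|^2\le\eta\int_\U(1+\chi)|\nabla_qu|^2dx\qquad\text{for all }u\in\CD .
\end{equation}
\end{itemize}
\end{thm}

\subsection{Isolation}

\begin{thm}\label{isol:thm}
Let \eqref{coef:eq} hold, and let $\lambda$ be an eigenvalue of $H$. Then for
every $n$ there are real functions $\chi_1,\dots,\chi_n\in C_0^\infty(\U)$
such that $0$ is an isolated point of the set
\[
Z=\{s\in\C^n:\ \om_s\text{ is degenerate}\},\qquad
\om_s=1+s_1\chi_1+\dots+s_n\chi_n .
\]
\end{thm}

\begin{proof}
We use induction. For $n=0$ there is nothing to prove. Suppose that
$\chi_1,\dots,\chi_n$ have been found. Choose a ball $B\subset\C^n$ centred at
$0$ such that $Z\cap\overline B=\{0\}$ and $|\om_s-1|\le1/4$ for
$s\in\overline B$. If $n=0$, then $B$ is a point and $\p B=\emptyset$. Let
$\chi$ be given by Theorem~\ref{wire:thm}, and put
\[
Z'=\{(s,t)\in\C^n\times\C:\ \om_s+t\chi\text{ is degenerate}\}.
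\]

\underline{Step I.} \textsl{If $2\eta C_0<1$, then $Z'$ does not meet
$\overline B\times\{1\}$.}
Indeed, $\re(\om_s+\chi)\ge(1+\chi)/2$. By \eqref{energy:eq} and
\eqref{opaque:eq}, any $u$ in the kernel of $h_q(\om_s+\chi)$ satisfies
$\|u\|^2\le2\eta C_0\|u\|^2$, so $u=0$.

\underline{Step II.} \textsl{If $\eta$ is small enough, then $Z'$ does not
meet $\p B\times[0,1]$.}
Otherwise there are numbers $\eta_j\to0$, corresponding functions
$\chi^{(j)}$, points $s^{(j)}\to s\in\p B$ and numbers $t_j\in[0,1]$ such that
the factors $\om_{s^{(j)}}+t_j\chi^{(j)}$ are degenerate. Fix $k\in\R^d$, and
let $k_j'\to k$ be the points from Theorem~\ref{wire:thm}(i). Take $u_j$ with
$\|u_j\|=1$ in the kernel of $h_{k'_j}(\om_{s^{(j)}}+t_j\chi^{(j)})$. By
\eqref{energy:eq},
\begin{equation}\label{uj:eq}
\int_\U\Bigl(\frac12+t_j\chi^{(j)}\Bigr)|\nabla_{k_j'}u_j|^2dx\le C_0 .
\end{equation}
After passing to a subsequence, $u_j\to u$ weakly in $\CD$ and strongly in
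$L^2$. In particular $\|u\|=1$.

Let $f\in\CD$ satisfy $|f|+|\nabla f|\le1$, and let $f_j'$ be as in
\eqref{invis:eq}. Then
\[
h_{k_j'}(\om_{s^{(j)}})[u_j,f_j']
=-t_j\int_\U\chi^{(j)}\BG\nabla_{k_j'}u_j\cdot\overline{\nabla_{k_j'}f_j'}\,dx .
\]
By the Cauchy--Schwarz inequality, \eqref{uj:eq} and \eqref{invis:eq}, the
right-hand side is $O(\eta_j^{1/2})$. The left-hand side tends to
$h_k(\om_s)[u,f]$, because the forms converge in $\CB$ and $f'_j\to f$ in
$\CD$. The multiples of such functions $f$ are dense in $\CD$, so $u$ lies in
the kernel of $h_k(\om_s)$. As $k$ was arbitrary, $s\in Z\cap\p B$. This is a
contradiction.

\underline{Step III.}
Fix $\eta$ for which both conclusions hold. Let $D\subset\C$ be a small
connected open neighbourhood of $[0,1]$. Then $\re(\om_s+t\chi)\ge1/2$ on
$\overline B\times D$, so $Z'$ is closed in $\overline B\times D$ and analytic
in $B\times D$. By Step II and compactness, we may assume that $Z'$ does not
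meet $\p B\times D$. Hence the projection
\[
Z'\cap(B\times D)\to D,\qquad(s,t)\mapsto t,
\]
is proper. By Remmert's theorem, the image of an analytic set under a proper
holomorphic map is analytic \cite{Ch}. By Step I the image does not contain
$t=1$, so it is discrete in $D$. Thus every point of $Z'$ near the origin has
$t=0$, and then $s\in Z\cap B=\{0\}$. It remains to set $\chi_{n+1}=\chi$.
\end{proof}

\begin{rem}
The function $\chi$ is very large, and the operator at $t=1$ is far from $H$.
It enters only through analytic continuation. The conclusion of the theorem
concerns arbitrarily small smooth perturbations of $H$.
\end{rem}

\section{Proof of Theorems \ref{main:thm} and \ref{lb:thm}}\label{proof:sect}

\begin{proof}[Proof of Theorem \ref{main:thm}]
Consider either of the two operators \eqref{two:eq}. For
$p=(w,\theta,\lambda)\in\CX\times\Theta\times\R$ let $A_k(p)\in\CB$ be the
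form $h_k(1)$ built from its coefficients and the number $\lambda$. Writing
$\overline{\nabla_kv}=\nabla\bar v-i(k-\ba)\bar v$, we see that $A_k(p)$
extends holomorphically to a complex neighbourhood of each real $p$. Let $\CF$
be the set of real $p$ for which no $A_k(p)$, $k\in\R^d$, is invertible.

By Proposition~\ref{fl:prop}, the exceptional functions $w$ form the
projection of $\CF$ to $\CX$. By Lemma~\ref{proj:lem}(i) it suffices to prove
that $\CF$ has infinite codimension. By separability it is enough to show that
for every $n\ge1$ and $p_0\in\CF$ the part of $\CF$ near $p_0$ has codimension
at least $n$. Including the first component of $p_0$ in the coefficients, we
may assume that $p_0=(0,\theta_0,\lambda_0)$.

\underline{Step I.}
Apply Theorem~\ref{isol:thm} to the operator at $p_0$ with
$\lambda=\lambda_0$. Take a small ball $B$ centred at $0$ with
$Z\cap\overline B=\{0\}$. By compactness there are $k_1,\dots,k_N$ such that
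for each $s\in\p B$ one of the forms $h_{k_j}(\om_s)$ is invertible. The
points of $B$ at which none of them is invertible form a compact analytic set,
which is finite. Let $\Delta_j$ be the function \eqref{det:eq} associated with
$A_{k_j}(p_0)=h_{k_j}(1)$. We have shown that
\begin{equation}\label{isol:eq}
s\mapsto\bigl(\Delta_j(h_{k_j}(\om_s))\bigr)_{j=1}^N
\quad\text{has an isolated zero at }s=0 .
\end{equation}
Put $F(p)=(\Delta_j(A_{k_j}(p)))_{j=1}^N$. This map is holomorphic near $p_0$
and vanishes on $\CF$. We claim that there are $w_1,\dots,w_n\in\CX$ such that
\begin{equation}\label{slice:eq}
s\mapsto F(s_1w_1+\dots+s_nw_n,\theta_0,\lambda_0)
\quad\text{has an isolated zero at }0\in\C^n .
\end{equation}
By Lemma~\ref{graph:lem} this will finish the proof.

\underline{Step II.} \textsl{The conformal factor.}
Let $\CY$ be the closure of $\CX+i\CX$ in $L^\infty(\U)$. The map
$w\mapsto F(w,\theta_0,\lambda_0)$ extends holomorphically to a neighbourhood
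of $0$ in $\CY$ by the formula $(\Delta_j(h_{k_j}(e^w)))_j$. The functions
$\Phi(s)=\log\om_s$ belong to $C_0^\infty(\U)\subset\CY$. Now \eqref{slice:eq}
follows from \eqref{isol:eq} and Lemma~\ref{linear:lem}.

\underline{Step III.} \textsl{The potential.}
Identify a potential $w$ with the form $\int wu\bar v\,dx$, and let $\CY$ be
the closure of $\CX+i\CX$ in $\CB$. The map $w\mapsto F(w,\theta_0,\lambda_0)$
extends holomorphically to a neighbourhood of $0$ in $\CY$ by the formula
$(\Delta_j(h_{k_j}(1)+w))_j$. By the Sobolev inequality, the form
\begin{equation}\label{lower:eq}
\int_\U\bigl[\mathbf f\cdot\nabla(u\bar v)+Qu\bar v\bigr]dx
\end{equation}
has norm at most $C(\|\mathbf f\|_{L^d}+\|Q\|_{L^{d/2}})$ in $\CB$. For
$\mathbf f,Q\in C_0^\infty(\U)$ it is the potential $Q-\dv\mathbf f$.
Consequently $\CY$ contains all forms \eqref{lower:eq} with bounded measurable
$\mathbf f$ and $Q$.

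We use the usual substitution that turns a scalar factor into a potential,
cf. \cite[Lemma 3.1]{SS}. Let $\phi=\om_s^{1/2}$ and
$\bb=\phi^{-1}\nabla\phi$. Note that $\phi=1$ near $\p\U$ and that
$\bar v\,\nabla_ku+u\,\overline{\nabla_kv}=\nabla(u\bar v)$. A direct
calculation gives
\[
h_k(\om_s)[u/\phi,\,v/\bar\phi]=h_k(1)[u,v]+\Phi(s)[u,v],
\]
where $\Phi(s)$ is the form \eqref{lower:eq} with
\[
\mathbf f=-\BG\bb,\qquad Q=\BG\bb\cdot\bb+(\om_s^{-1}-1)(V-\lambda_0).
\]
Thus $\Phi$ is a holomorphic $\CY$-valued map, independent of $k$, with
$\Phi(0)=0$. The forms $h_k(1)+\Phi(s)$ and $h_k(\om_s)$ are invertible for
the same $s$. So \eqref{slice:eq} again follows from \eqref{isol:eq} and
Lemma~\ref{linear:lem}.

The set $\CN$ is the union of the two exceptional sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lb:thm}]
Put $\mu=(\det g)^{1/2}$, $\BG=\mu g^{-1}$ and $\nu=(d-2)/4$. Let $u$ be an
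$L^2$-eigenfunction of the Laplace--Beltrami operator of $e^wg$ with
eigenvalue $\lambda$, so that
$-\dv(e^{2\nu w}\BG\nabla u)=\lambda\mu e^{dw/2}u$. Then $e^{\nu w}u$ lies in
the kernel of $-\dv\BG\nabla+\Psi(w,\lambda)$, where
\[
\Psi(w,\lambda)=\nu\dv\BG\nabla w+\nu^2\,\BG\nabla w\cdot\nabla w
-\lambda\mu e^w .
\]
Hence $\Psi(w,\lambda)$ belongs to the set $\CN\subset H^l(\U)$ given by
Theorem~\ref{main:thm} for the single operator $-\dv\BG\nabla$. The map
$\Psi:H^{l+2}\times\R\to H^l$ is real-analytic. Its differential in $w$ is a
compact perturbation of $\nu\dv\BG\nabla$, and so is Fredholm. By
Lemma~\ref{proj:lem}, the set $\Psi^{-1}(\CN)$ and its projection to $H^{l+2}$
have infinite codimension. Since there is no singular continuous spectrum, the
theorem follows.
\end{proof}

\section{Construction of the wires}\label{constr:sect}

In this section we prove Theorem~\ref{wire:thm}. The number $\eta$ is fixed,
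and four small parameters $h,\e,\varkappa,\delta$ are chosen in this order.
Constants denoted by $C$ may depend on $\eta$, but not on these parameters.
Constants denoted by $C'$ may also depend on $h$, $\e$ and the curves chosen
below, but not on $\varkappa$, $\delta$, $k$ or $f$. We fix a bounded Borel
representative of $\ba$.

\subsection{Contacts}
By the H\"older and Sobolev inequalities there is a compact set $K\subset\U$
such that
\begin{equation}\label{K:eq}
\int_{\U\setminus K}|u|^2dx\le\frac\eta2\|\nabla|u|\|^2+\frac12\|u\|^2,
\qquad u\in\CD .
\end{equation}
Let $2h$ be smaller than $\dist(K,\p\U)$ and than the injectivity radius of
$\R^d/\Gamma$. Let $x_1,\dots,x_M$ be a maximal $h/2$-separated subset of $K$,
and let $B_j$ be the ball of radius $h$ centred at $x_j$. Then $M\le Ch^{-d}$,
and the balls $B_j+y$ cover $K$ whenever $|y|<h/2$. Define
\begin{equation}\label{beta:eq}
\beta_j(x)=h^d|x-x_j|^{1-d}\,\mathbf 1_{B_j}(x),\qquad
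\beta=\sum_j\beta_j,\qquad\text{so that}\quad\int\beta\,dx\le Ch .
\end{equation}
For a Lipschitz function $v$, a unit vector $\xi$ and $0<r<h$ we have
\[
|v(x_j+r\xi)-v(x_j)|^2\le h\int_0^h|\nabla v(x_j+t\xi)|^2dt .
\]
Integration in polar coordinates gives
\begin{equation}\label{poincare:eq}
\int_{B_j}|v|^2dx\le Ch^d|v(x_j)|^2+h\int\beta_j|\nabla v|^2dx .
\end{equation}

\subsection{Loops}
Choose $\gamma\in\Gamma$ with $|\gamma|\ge\pi/\eta$. Since $\Om$ is connected,
there is a closed piecewise smooth path $\ell$ in $\U$ whose lift to $\Om$ has
increment $\gamma$. Let $\ell_j^0$ be a closed path that goes from $x_j$ to
$\ell$, runs once along $\ell$, and returns to $x_j$ the way it came. For
every $y$, a smooth vector field has the same circulation along $\ell_j^0+y$
as along $\ell+y$. Let $L$ be strictly greater than the lengths of all the
$\ell_j^0$. Choose $\rho\in(0,h/4)$ such that their $4\rho$-neighbourhoods lie
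in $\U$, and put $T=Lh^{d-1}$.

Given $\e\in(0,1/10)$, take a smooth real vector field $\tilde\ba$ on
$\R^d/\Gamma$ with
\begin{equation}\label{approx:eq}
ML\,\|\ba-\tilde\ba\|^2<\e^2L^{-1}\operatorname{vol}\{|y|<\rho\}.
\end{equation}
As $d\ge3$, by general position the paths $\ell_j^0$ can be approximated in
$W^{1,1}$ by pairwise disjoint smooth embedded closed curves $\ell_j$ passing
through $x_j$. We take the approximation so close that $\ell_j$ is homotopic
to $\ell_j^0$, lies in its $\rho$-neighbourhood, has length $|\ell_j|\le L$,
and satisfies
\begin{equation}\label{circ:eq}
\Bigl|\int_{\ell_j+y}\tilde\ba\cdot dx-\int_{\ell+y}\tilde\ba\cdot dx\Bigr|<\e
\qquad\text{for }|y|\le\rho .
\end{equation}
Note that $|\ell_j|\ge|\gamma|>1$. By Fubini's theorem and \eqref{approx:eq},
the mean value of
\[
E(y)=\sum_j\int_{\ell_j+y}|\ba-\tilde\ba|^2ds
\]
over the ball $|y|<\rho$ is less than $\e^2/L$. So $E$ has a Lebesgue point
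$z$ in this ball with $E(z)<\e^2/L$. We translate $x_j$, $B_j$, $\beta_j$,
$\ell$ and $\ell_j$ by $z$, and keep the notation. Then $0$ is a Lebesgue
point of $E$ with $E(0)<\e^2/L$. The balls $B_j+y$ cover $K$ for $|y|<h/4$,
and by \eqref{circ:eq}
\begin{equation}\label{alpha:eq}
\int_{\ell_j}\tilde\ba\cdot dx=\alpha+\e_j,\qquad|\e_j|<\e,\qquad
\text{where }\ \alpha=\int_\ell\tilde\ba\cdot dx .
\end{equation}

Let $J_\delta\ge0$ be a standard mollifier supported in the ball
$|y|\le\delta$, where $\delta<\rho$. Let $ds_j$ be the arc length measure on
$\ell_j$. We define
\begin{equation*}
\chi=J_\delta*\mathfrak m,\qquad\mathfrak m=\beta\,dx+T\sum_jds_j .
\end{equation*}
Then $\chi\in C_0^\infty(\U)$ and $\chi\ge0$. For small $\delta$ we have
\begin{equation}\label{E:eq}
\int J_\delta(y)E(y)\,dy<\e^2/L .
\end{equation}

\subsection{Proof of Theorem \ref{wire:thm}(ii)}
Choose $q$ with $q\cdot\gamma=\alpha+\pi$. By density it suffices to consider
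functions $u\in\CD$ that are smooth in $\U$. By \eqref{E:eq}, the set
$Y=\{|y|\le\delta:E(y)\le2\e^2/L\}$ satisfies $\int_YJ_\delta\,dy\ge1/2$. For
$y\in Y$ we have $\int_{\ell_j+y}|\ba-\tilde\ba|\,ds\le\sqrt2\,\e$. Together
with \eqref{alpha:eq} this shows that for small $\delta$ the number
\[
\vartheta=\int_{\ell_j+y}(q-\ba)\cdot dx
\]
differs from $\pi$ by less than $4\e$. In particular
$|e^{i\vartheta}-1|\ge1$. Integrate the derivative of the function
$u\exp\bigl(i\int(q-\ba)\cdot dx\bigr)$ once around $\ell_j+y$, starting from
$x_j+y$. We obtain
\[
|u(x_j+y)|\le|e^{i\vartheta}-1|\,|u(x_j+y)|\le\int_{\ell_j+y}|\nabla_qu|\,ds,
\]
and therefore
\[
h^d|u(x_j+y)|^2\le hT\int_{\ell_j+y}|\nabla_qu|^2ds .
\]
Apply \eqref{poincare:eq} to $v=|u(\,\cdot+y)|$ and sum over $j$. This gives
\[
\int_K|u|^2dx\le Ch\int|(\nabla_qu)(x+y)|^2\,d\mathfrak m(x),\qquad y\in Y .
\]
Integrating over $Y$ with the weight $J_\delta$, we get
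$\int_K|u|^2dx\le2Ch\int\chi|\nabla_qu|^2dx$. If $h$ is so small that
$2Ch\le\eta/2$, then this bound and \eqref{K:eq} imply \eqref{opaque:eq}.

\subsection{Proof of Theorem \ref{wire:thm}(i)}
Given $k$ with $|k|\le\eta^{-1}$, choose $k'$ such that
\[
k'\cdot\gamma\in\alpha+2\pi\Z,\qquad|k'-k|\le\pi/|\gamma|\le\eta .
\]
Take pairwise disjoint closed tubular neighbourhoods of the curves $\ell_j$ in
$\U$. Write a point of the $j$-th one as $x=\ell_j(s)+\mathbf n$. Here $s$ is
the arc length measured from $x_j$, and $\mathbf n$ is normal to the curve.
Put $r_j=|\mathbf n|=\dist(x,\ell_j)$ and
\[
\varphi_j(x)=\int_0^s\bigl(\tilde\ba(\ell_j(t))-k'\bigr)\cdot\dot\ell_j(t)\,dt
-\frac{\e_js}{|\ell_j|}+\bigl(\tilde\ba(\ell_j(s))-k'\bigr)\cdot\mathbf n .
\]
By \eqref{alpha:eq} and the choice of $k'$, the function $e^{i\varphi_j}$ is
single-valued and smooth. It equals $1$ at $x_j$, and
$|\nabla\varphi_j-\tilde\ba+k'|\le\e+C'r_j$. Let $f\in\CD$ satisfy
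$|f|+|\nabla f|\le1$. Then $f_j=f(x_j)e^{i\varphi_j}$ satisfies
\begin{equation}\label{fj:eq}
\begin{gathered}
|\nabla_{k'}f_j|\le\e+C'r_j+|\ba-\tilde\ba|,\\
|\nabla f_j|\le C',\qquad|f_j-f|\le C'\dist(x,x_j).
\end{gathered}
\end{equation}

Let $\zeta(r)$ equal $1$ for $r\le\varkappa^2$, vanish for $r\ge\varkappa$,
and be linear in $\log r$ in between. For small $\varkappa$ define
\[
f'=f+\sum_j\zeta(r_j)(f_j-f)\in\CD .
\]
By \eqref{fj:eq}, $|f'-f|+|\nabla(f'-f)|\le\psi$, where
\[
\psi=C'\sum_j\bigl(\mathbf 1_{\{r_j<\varkappa\}}
+|\zeta'(r_j)|\dist(x,x_j)\bigr)
\]
is bounded and does not depend on $k$ or $f$. In the $j$-th tube the functions
$\beta_l$ with $l\ne j$ are bounded, and $\dist(x,x_j)\ge r_j$. Since $d\ge3$,
it follows that $(1+\beta)\dist(x,x_j)^2\le C'r_j^{3-d}$ there. Hence
\[
\int(1+\beta)\psi^2dx\le C'\sum_j\int_{r_j<\varkappa}(1+\beta)\,dx
+C'\int_0^\varkappa|\zeta'(r)|^2\,r^{3-d}\,r^{d-2}dr .
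\]
The last integral equals $1/|\log\varkappa|$, so the right-hand side tends to
zero with $\varkappa$. Fix $\varkappa$ for which it is less than $h$. Then
$\|f'-f\|_{H^1}^2\le h$.

It remains to estimate the two parts of $\int\chi|\nabla_{k'}f'|^2dx$. We have
$|\nabla_{k'}f'|\le C(1+\psi)$, and $J_\delta*\beta\to\beta$ in $L^1$. So by
\eqref{beta:eq}, for small $\delta$,
\[
\int(J_\delta*\beta)|\nabla_{k'}f'|^2dx
\le C\int(J_\delta*\beta)(1+\psi^2)\,dx\le Ch .
\]
If $\delta<\varkappa^2$, then $f'=f_j$ near the support of $J_\delta*ds_j$. By
\eqref{fj:eq} and \eqref{E:eq},
\[
T\sum_j\int(J_\delta*ds_j)|\nabla_{k'}f'|^2dx
\le3T\bigl(ML\e^2+\e^2/L\bigr)+C'\delta^2 .
\]
Thus the left-hand side of \eqref{invis:eq} is at most
$Ch+6TML\e^2+C'\delta^2$. The numbers $T$, $M$, $L$ were fixed before $\e$.
Choosing first $h$, then $\e$, and finally $\delta$, we make each of the three
terms smaller than $\eta/3$. None of these choices depends on $k$ or $f$.
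Theorem~\ref{wire:thm} is proved. \qed

\section{General properties of analytic sets}\label{an:sect}

We use three standard facts, all of which can be found in \cite{Ch}.
\begin{itemize}
\item A compact analytic subset of a domain in $\C^n$ is finite.
\item If $P:(\C^n,0)\to(\C^M,0)$ is a holomorphic germ and $S\ni0$ is an
analytic set in $\C^M$, then $\dim_0P^{-1}(S)\ge\dim_0S+n-M$.
\item The tangent cone of $S$ at $0$ is an algebraic cone of dimension
$\dim_0S$.
\end{itemize}

\begin{lem}\label{linear:lem}
Let $\CY$ be a complex Banach space, and let $\CX\subset\CY$ be a real linear
subspace such that $\CX+i\CX$ is dense. Let $F:(\CY,0)\to(\C^N,0)$ and
$\Phi:(\C^n,0)\to(\CY,0)$ be holomorphic germs such that $0$ is an isolated
zero of $F\circ\Phi$. Then there are $w_1,\dots,w_n\in\CX$ such that $0$ is an
isolated zero of $F(s_1w_1+\dots+s_nw_n)$, $s\in\C^n$.
\end{lem}

\begin{proof}
Take a small ball $B$ centred at $0$ such that $F\circ\Phi\ne0$ on $\p B$.
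Truncating the Taylor series and approximating its coefficients, we can
approximate $\Phi$ uniformly on $\overline B$ by a map
$\sum_{j=1}^MP_j(s)v_j$. Here $v_j\in\CX$, and the $P_j$ are polynomials
vanishing at $0$. For a close approximation, the composition of $F$ with this
map has no zeros on $\p B$, and hence has finitely many in $B$.

Let $S$ be the germ at $0$ of the set $\{z\in\C^M:F(\sum z_jv_j)=0\}$. We have
shown that $\dim_0P^{-1}(S)=0$, so $\dim_0S\le M-n$. Consider the linear maps
$\Lambda:\C^n\to\C^M$ that send no non-zero vector into the tangent cone of
$S$. They form a non-empty Zariski open set, so one of them has a real matrix.
For this map $0$ is isolated in $\Lambda^{-1}(S)$. Take
$w_l=\sum_j\Lambda_{jl}v_j$.
\end{proof}

Below $\CP$ and $\CP_1$ are separable real Banach spaces.

\begin{lem}\label{graph:lem}
Let $F$ be a $\C^N$-valued holomorphic map defined near $p_0\in\CP$ in the
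complexification of $\CP$. Suppose that for some $w_1,\dots,w_n\in\CP$ the
origin is an isolated zero of $F(p_0+\sum s_jw_j)$, $s\in\C^n$. Then the real
zeros of $F$ near $p_0$ form a set of codimension at least $n$.
\end{lem}

\begin{proof}
The vectors $w_j$ are linearly independent. Write $p=p_0+\sum s_jw_j+p'$,
where $p'$ lies in a closed complement $\CP'$ of their span. There is a small
complex ball $B$ such that $F(\,\cdot\,,p')$ has no zeros on $\p B$ for all
small $p'$. Hence it has finitely many zeros in $B$. It is therefore enough to
prove the following statement.

\textsl{Let $f$ be a real-analytic map from an open subset of
$\R^n\times\CP'$ to a Euclidean space, and let the zeros of $f(\,\cdot\,,p')$
be isolated for every $p'$. Then the zero set of $f$ is covered by countably
many graphs $s=\psi(p')$ of real-analytic maps defined on open subsets of
$\CP'$.}

For $n=0$ this is trivial. Let $n\ge1$. At any of its zeros, $f$ does not
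vanish identically in the direction of $s_n$. So for some $j\ge0$ and $l$ the
function $\phi=\p_{s_n}^jf_l$ satisfies $\phi=0$ and $\p_{s_n}\phi\ne0$ at
that point. By the implicit function theorem and separability, the sets
$\{\phi=0,\ \p_{s_n}\phi\ne0\}$ are covered by countably many analytic graphs
$s_n=\psi(s_1,\dots,s_{n-1},p')$. The restriction of $f$ to each of them
satisfies the hypothesis with $n-1$ in place of $n$. The statement follows by
induction.
\end{proof}

\begin{lem}\label{proj:lem}
\textup{(i)} If $\CF\subset\CP\times\R^m$ has infinite codimension, then so
does its projection to $\CP$.

\textup{(ii)} Let $\Psi:\CP_1\to\CP$ be a real-analytic map whose differential
is everywhere Fredholm. If $\CN\subset\CP$ has infinite codimension, then so
does $\Psi^{-1}(\CN)$.
\end{lem}

\begin{proof}
Note first that if a real-analytic map into a Euclidean space has rank at
least $n$ everywhere, then its zero set has codimension at least $n$. Indeed,
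locally $n$ of its components form a submersion.

(i) It suffices to treat $m=1$. Let $S=\{f=0\}$, where $f=f(p,t)$ is an
analytic submersion into $\R^n$, and let $(p,t)\in S$. There are two cases. If
$f(p,\cdot\,)$ vanishes near $t$, then $(p,t')\in S$ for some rational $t'$.
Otherwise some function $\phi=\p_t^jf_l$ satisfies $\phi=0$ and $\p_t\phi\ne0$
at $(p,t)$, and the equation $\phi=0$ can be solved locally for $t$. In both
cases $f(p,\psi(p))=0$, where $\psi$ belongs to a fixed countable collection
of analytic functions on open subsets of $\CP$. Each map
$p\mapsto f(p,\psi(p))$ has rank at least $n-1$. So the projection of $S$ has
codimension at least $n-1$, and $n$ is arbitrary.

(ii) Each point of $\CP_1$ has a neighbourhood in which the codimension of the
range of $d\Psi$ is bounded by some number $r$. If $f$ is a submersion into
$\R^{n+r}$, then $f\circ\Psi$ has rank at least $n$ in this neighbourhood. It
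remains to cover $\CP_1$ by countably many such neighbourhoods.
\end{proof}

\end{document}
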